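# The period module of $\mathrm{GL}_r(D)$ for an inner involution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a $p$-adic field, $G=\mathrm{GL}_r(D)$ an inner form of $\mathrm{GL}_{2n}(F)$, and $H$ the centralizer of a quadratic étale algebra. The conjecture of Prasad and Takloo-Bighash, now a theorem for the trivial character, determines the tempered quotients of $C_c^\infty(H\backslash G)$. We determine this $G$-module itself. In every Bernstein block it is an explicit subquotient of the polynomial representation of an affine Hecke algebra, or a sum of two such, prescribed by parities and root numbers. For split $G$, it is a space of regular families of Whittaker functions over symplectic parameters. The same holds for Shalika periods, and there is an analogue for Galois periods.

2020 Mathematics Subject Classification: 22E50, 11F70.

Keywords and Phrases: Distinguished representation, Root number, Symplectic parameter, Paley–Wiener theorem, Affine Hecke algebra.

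## 1. Introduction

**1.1.** Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ arbitrary. Let $D$ be a central division $F$-algebra of reduced degree $d$, and let $G=\mathrm{GL}_r(D)$ with $rd=2n$. Let $K$ be a quadratic étale subalgebra of $\mathrm M_r(D)$ and $H$ its centralizer in $G$. If $K=F\times F$, we require $r=2k$ and $H=\mathrm{GL}_k(D)\times\mathrm{GL}_k(D)$.

For a symplectic parameter $\phi$, let $\varepsilon(\phi)$ be its root number, and put
$$\varepsilon_K(\phi)=\omega_{K/F}(-1)^{\dim\phi/2}\,\varepsilon(\phi)\,\varepsilon(\phi\otimes\omega_{K/F}).$$
Write $\pi_\phi$ for the representation attached to a tempered parameter $\phi$ of $G$. The following theorem is known.

**Theorem 1.1.** *The representation $\pi_\phi$ is $H$-distinguished if and only if:*

(a) *$\phi$ is symplectic;*

(b) *$\varepsilon_K(\phi_0)=(-1)^{\dim\phi_0/d}$ for every irreducible selfdual $\phi_0$ of odd multiplicity in $\phi$.*

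*If $K=F\times F$, an element exchanging the two factors of $H$ acts on the invariant form by $\varepsilon(\phi)$.*

**1.2.** This generalization of the Tunnell–Saito theorem originates in a conjecture of Prasad and Takloo-Bighash [PTB]. When $K$ is a field, Xue [Xue] proved the direct implication for discrete series. Sécherre [Sé] proved the converse for cuspidal representations when $p\neq2$, and Matringe [Ma2] removed that restriction. Suzuki [Su] and Suzuki–Xue [SX] reduced the general case to the cuspidal one. The case $K=F\times F$ is in [ALMSY]. The statement above combines [Ma2, Theorem 1.2] with the main theorem of [ALMSY].

We also use multiplicity one: $\dim\operatorname{Hom}_H(\pi,\mathbb C)\le1$ for irreducible $\pi$ ([Guo, BM, JR, ALMSY]).

**1.3.** Theorem 1.1 lists some of the quotients of the *period module*
$$\mathcal S_K=C_c^\infty(H\backslash G).$$
This module controls the invariant forms, and the higher Ext groups, of all smooth representations. It is also the object for which relative Langlands duality predicts a description in terms of parameters. Our purpose is to compute it.

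For even $r$ we treat at the same time the module $\mathcal S_{\rm Sh}$, compactly induced from the Shalika subgroup and its Shalika character. Let $\Phi_K$ be the set of tempered parameters of $G$ satisfying (a) and (b), and put $\Phi_{\rm Sh}=\Phi_{F\times F}$. We write $(\mathcal S,\Phi)$ for any of these pairs. We call $K=F\times F$ the *linear case*.

Suppose first that $D=F$, and fix a Whittaker datum. Let $\mathcal R$ be the ring of functions on $\Phi$ given by the elements of the Bernstein centre. In the linear case, adjoin to it the function $\phi\mapsto\varepsilon(\phi)$.

**Theorem 1.2.** *Let $G=\mathrm{GL}_{2n}(F)$. Then $\mathcal S$ is isomorphic to the $G$-module of all families $(W_\phi)_{\phi\in\Phi}$ such that:*

1. *$W_\phi$ belongs to the Whittaker model of $\pi_\phi$;*
2. *some open subgroup of $G$ fixes all the $W_\phi$;*
3. *for each $g\in G$, the function $\phi\mapsto W_\phi(g)$ belongs to $\mathcal R$.*

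Thus conditions (a) and (b), which concern only tempered representations, determine the entire module.

**1.4.** For an arbitrary inner form we use Hecke algebras. A block $\mathfrak s$ of $G$ is the module category of an affine Hecke algebra $\mathcal H$ of type A. This algebra acts on a ring $\mathcal A$ of Laurent polynomials, and its centre $Z$ consists of the symmetric ones. The maximal ideals $\mathfrak m_z$ of $Z$ correspond to the cuspidal supports $z$ in $\mathfrak s$.

Let $\Delta\in\mathcal A$ be the product, over the factors of $\mathcal H$, of the polynomials $\prod_{i<j}(x_i-qx_j)$ (see 3.1). For a set $\Sigma$ of cuspidal supports, define the $\mathcal H$-module
$$\mathcal M(\Sigma)=\bigcap_{z\in\Sigma}(\Delta\mathcal A+\mathfrak m_z\mathcal A)\ \Big/\ \bigcap_{z\in\Sigma}\mathfrak m_z\mathcal A .\tag{1.1}$$

**Theorem 1.3.** *Let $G=\mathrm{GL}_r(D)$, let $\mathfrak s$ be any block, and let $\Sigma$ be the set of cuspidal supports of the $\pi_\phi$ in $\mathfrak s$ with $\phi\in\Phi$.*

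1. *If $K$ is a field, and in the Shalika case, the $\mathfrak s$-component of $\mathcal S$ is $\mathcal M(\Sigma)$.*
2. *In the linear case it is $\mathcal M(\Sigma^+)\oplus\mathcal M(\Sigma^-)$, where $\Sigma^\pm\subset\Sigma$ is defined by $\varepsilon(\phi)=\pm1$.*

For example, take the Iwahori block of $\mathrm{GL}_2(F)$, and write $x=x_1=x_2^{-1}$. The modules are as follows.

| Model | Module |
|---|---|
| $K/F$ unramified | $\mathbb C[x^{\pm1}]$ |
| $K/F$ ramified | $(x+\sqrt q)\,\mathbb C[x^{\pm1}]$ |
| $K=F\times F$ | $(x+\sqrt q)\,\mathbb C[x^{\pm1}]\oplus\mathrm{St}$ |
| Shalika | $(x^2-q)\,\mathbb C[x^{\pm1}]$ |

**1.5.** Theorem 1.2 can be restated on the space of parameters. Let $\mathcal Z$ be the scheme of Weil–Deligne representations on $\mathbb C^{2n}$. Let $\mathcal E$ be the family of representations of $\mathrm{GL}_{2n}(F)$ over $\mathcal Z$ defined by Emerton and Helm [EH] (see 7.2). Let $\mathcal Y\subset\mathcal Z$ be the reduced Zariski closure of the set of $\mathrm{Sp}_{2n}$-valued parameters belonging to $\Phi$. In the linear case, take instead the disjoint union of the two closures given by $\varepsilon(\phi)=\pm1$.

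**Corollary 1.4.** *For $G=\mathrm{GL}_{2n}(F)$, the module $\mathcal S$ is isomorphic to the space of smooth vectors of*
$$\operatorname{Hom}_{\mathcal O(\mathcal Z)}\big(\mathcal E,\mathcal O(\mathcal Y)\big)^{\mathrm{Sp}_{2n}} .$$

Ben-Zvi, Sakellaridis and Venkatesh [BZSV] predict that periods correspond to explicit sheaves on the stack of parameters. Takaya and Lin [TL] formulate this prediction over $p$-adic fields. The representation of $G$ underlying a sheaf is expected to be obtained by applying $\operatorname{RHom}(\mathcal E,-)$ ([Hel, BCHN, Zhu]).

The Shalika period is dual to $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$, and for it Corollary 1.4 is the degree zero part of the predicted identity, in every block. We do not prove that the higher $\operatorname{Ext}^i(\mathcal E,\mathcal O(\mathcal Y))^{\mathrm{Sp}_{2n}}$ vanish. Nor do we prove the full conjecture on $\mathrm{Bun}_G$.

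**1.6.** The closest general result is the Paley–Wiener theorem of Delorme, Harinck and Sakellaridis [DHS]; see also [YD]. It describes $C_c^\infty$ of a symmetric space through boundary degenerations and scattering operators. It does not determine the permitted poles, and it does not involve Langlands parameters.

Sakellaridis [Sa] computed the spherical vectors for a large class of varieties. Chan and Savin [CS] computed the Hecke modules of the Gelfand–Graev representation. Scalar Paley–Wiener theorems for Bessel distributions are due to Beuzart-Plessis [BP2] and, for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$, to Coutens [Co]. These scalar theorems concern Whittaker coinvariants, which do not detect non-generic subquotients.

**1.7.** Our proof has two steps. First, in section 5, we bound the periods of certain standard modules. This implies that the Whittaker coinvariants of $\mathcal S$, or their analogue for inner forms, are free of rank one over the expected ring. We obtain an embedding of $\mathcal S$ into the module of Theorem 1.3, and the cokernel has no generic subquotient. The idea of recovering a family from its Whittaker coinvariants comes from [EH].

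Second, we embed the larger module back into $L^2(H\backslash G)$. The cokernel then vanishes because of the following result, which follows from Theorem 4.5.

**Theorem 1.5.** *Every non-zero subrepresentation of $L^2(H\backslash G)^\infty/C_c^\infty(H\backslash G)$ has a generic irreducible subquotient.*

To prove it, we rescale a function along points where its decay is slowest. The limit gives a morphism to a standard module, and such a module has generic socle.

**1.8.** Here are two further consequences.

**Corollary 1.6.** (1) *In every block, $\operatorname{End}_G(\mathcal S)$ is the ring of functions on $\Sigma$ generated by the Bernstein centre and, in the linear case, by the root number.*

(2) *If $G=\mathrm{GL}_{2n}(F)$ and $K$ is a field, there is a morphism $\mathcal S_{\rm Sh}\to\mathcal S_K$ whose cokernel has no generic subquotient.*

**1.9.** In section 8 we prove the analogues of Theorems 1.2 and 1.3 for a Galois involution of an inner form of a general linear group.

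## 2. Notation

**2.1.** Representations are complex and, apart from Hilbert space representations, smooth. The functors $i_P$ and $r_P$ of parabolic induction and restriction are normalized, and $\delta_P=|\det\mathrm{Ad}|$ on the Lie algebra of $P$. For general linear groups we use the notation $\times$, and we put $\nu=|\mathrm{Nrd}|$.

For a unimodular closed subgroup $H$ with a character $\mu$, one has
$$\operatorname{Hom}_G(\operatorname{ind}_H^G\mu,\pi^\vee)=\operatorname{Hom}_H(\pi,\mu^{-1}).$$

**2.2.** We use the following facts from [Be1]. There are arbitrarily small compact open subgroups $J$, which we call *good*, such that $V\mapsto V^J$ identifies a finite product of blocks with the modules over the Hecke algebra $\mathcal H(G,J)$, and kills the other blocks. This algebra is finite over its centre, which is a finitely generated $\mathbb C$-algebra. Jacquet functors preserve finite generation.

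**2.3.** A unitary representation is *tempered* if it is weakly contained in the regular representation. Let $V$ be a smooth representation of countable dimension, with an invariant scalar product whose completion is tempered. Then this completion is a direct integral of irreducible tempered representations $\pi_y$. The isomorphism is given on $V$ by non-zero $G$-morphisms $p_y:V\to\pi_y$ (see [Be2]).

## 3. Preliminaries on Hecke algebras

**3.1.** Fix a block $\mathfrak s$ of $\mathrm{GL}_r(D)$. By the theory of semisimple types ([BuK, SS, MS]), it is equivalent to the category of modules over a tensor product $\mathcal H$ of affine Hecke algebras of type A. There is one factor for each inertial class of cuspidal representations in $\mathfrak s$.

Each factor has a parameter $q>1$. It is generated by Laurent polynomials $f$ in $x_1,\dots,x_m$ and by elements $T_1,\dots,T_{m-1}$. These satisfy the braid relations and
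$$(T_i-q)(T_i+1)=0,\qquad T_if-(s_if)T_i=(q-1)\frac{f-s_if}{1-x_{i+1}/x_i}.$$
Let $\mathcal A$ be the ring of Laurent polynomials in all the variables, and let $\mathfrak W$ be the product of the symmetric groups. Then $Z=\mathcal A^{\mathfrak W}$ is the centre of the block, and $\mathcal A$ is free over $Z$.

The equivalence is compatible with parabolic induction and unramified twists. It takes essentially square-integrable representations to the characters with $T_i=-1$. Hence it identifies $\mathfrak s$ with the Iwahori block of a product of split general linear groups, and it preserves tempered representations and standard modules. We use one symbol for a representation in $\mathfrak s$ and for its $\mathcal H$-module.

**3.2.** Let $e$ be the idempotent of the finite Hecke algebra attached to the character $T_i\mapsto-1$. We call an irreducible $\pi$ *generic* if $e\pi\neq0$. In the Iwahori block of a split general linear group this is the usual notion [BaM]. Hence, in every block, it means that $\pi$ is irreducibly induced from an essentially square-integrable representation.

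The theorems of Rodier, Zelevinsky and Jacquet–Shalika [JS] therefore give the following facts.

**(H1)** For each $z$ there is exactly one generic irreducible representation $\pi_z$ with cuspidal support $z$, and $\dim e\pi_z=1$. Irreducible tempered representations are generic.

**(H2)** Let $\sigma_1,\dots,\sigma_t$ be irreducible and tempered, and let $s_1\ge\dots\ge s_t$ be real. Every non-zero submodule $N$ of $\sigma_1\nu^{s_1}\times\dots\times\sigma_t\nu^{s_t}$ satisfies $eN\neq0$.

**(H3)** One has $e(i_PV)\simeq e_MV$ as $Z$-modules, where $e_M$ is the corresponding idempotent for the Levi factor $M$ of $P$.

Given $z$, group its members according to their real exponents. This defines
$$I_z=\sigma_1\nu^{s_1}\times\dots\times\sigma_t\nu^{s_t},\qquad s_1>\dots>s_t,\tag{3.1}$$
where each $\sigma_a$ is a product of unitary cuspidal representations, and so is irreducible and tempered. The $\mathcal H$-module $I_z$ has dimension $|\mathfrak W|$, and $\dim eI_z=1$. By (H2), its socle is $\pi_z$.

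**3.3.** Let $\mathcal H$ act on $\mathcal A$ by the polynomial representation: $\mathcal A$ acts by multiplication, and $T_i\cdot1=q$.

**Lemma 3.1.** *Let $\mathfrak a$ be an ideal of $Z$.*

1. *For every $\mathcal H$-module $N$, restriction to $eN$ gives $\operatorname{Hom}_{\mathcal H}(N,\mathcal A/\mathfrak a\mathcal A)\simeq\operatorname{Hom}_Z(eN,Z/\mathfrak a)$. In particular, no non-zero submodule of $\mathcal A/\mathfrak a\mathcal A$ is killed by $e$.*
2. *One has $\mathcal A/\mathfrak m_z\mathcal A\simeq I_z$, and the submodule $\pi_z$ is the image of $\Delta\mathcal A$.*

*Proof.* Let $\partial:\mathcal A\to Z$ be antisymmetrization followed by division by the Vandermonde polynomial. The pairing $\partial(ff')$ on $\mathcal A$ is perfect over $Z$. One has $ef=c\,\Delta\,\partial(f)$ with a constant $c\neq0$ ([Mac, 5.5]). Thus $e\mathcal A=Z\Delta$, and this generates the submodule $\Delta\mathcal A$.

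Since $e\mathcal H=e\mathcal A$ is free of rank one over $\mathcal A$, the map $f\mapsto(eh\mapsto\partial(hf))$ is an isomorphism of $\mathcal H$-modules
$$\mathcal A/\mathfrak a\mathcal A\simeq\operatorname{Hom}_Z(e\mathcal H,Z/\mathfrak a).$$
Adjunction gives (1).

By (1), there is a morphism $I_z\to\mathcal A/\mathfrak m_z\mathcal A$ which is injective on $eI_z$. It is injective by (H2), and bijective by dimension. The socle $\pi_z$ is generated by $eI_z$, so it is the image of $\Delta\mathcal A$. ∎

Take $\mathfrak a=\bigcap_{z\in\Sigma}\mathfrak m_z$. Since $\mathcal A$ is free over $Z$, the denominator of (1.1) is $\mathfrak a\mathcal A$. Therefore
$$\mathcal M(\Sigma)=\{f\in\mathcal A/\mathfrak a\mathcal A:\ f\bmod\mathfrak m_z\text{ lies in }\pi_z\subset I_z\text{ for all }z\in\Sigma\}.\tag{3.2}$$

## 4. Functions of non-compact support on a symmetric space

In this section $G$ is any connected reductive group over a $p$-adic field, and $\theta$ is an involution of $G$. We put $H=G^\theta$ and $X=H\backslash G$, and we fix a smooth unitary character $\mu$ of $H$.

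**4.1.** Consider the functions on $G$ which transform by $\mu$ on the left and are fixed on the right by an open subgroup. Let $\mathcal S(X)$ consist of those with compact support in $X$. Let $\mathcal B(X)$ consist of those for which
$$|f(x)|\operatorname{vol}(xJ)^{1/2}$$
is bounded on $X$. Here $J$ is any compact open subgroup: changing $J$ changes $\operatorname{vol}(xJ)$ by a bounded factor. The space $\mathcal B(X)$ is $G$-stable and contains the smooth vectors of $L^2(X,\mu)$.

A parabolic subgroup $P=MU$ is *$\theta$-split* if $\bar P=\theta(P)$ is opposite to $P$. We then take $M=P\cap\bar P$ and put $X_M=(M\cap H)\backslash M$. The polar decomposition ([BO, DS]) reads
$$G=\bigcup_i HA_i^-\Omega .\tag{4.1}$$
The union is finite, and $\Omega$ is a compact set containing $1$. Each $A_i$ is maximal among the split tori on which $\theta$ acts by inversion. The cone $A_i^-$ is defined by $|\alpha|\le1$ for the roots $\alpha$ of $A_i$ in a minimal $\theta$-split parabolic subgroup $P_i$.

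Let $\chi_j$ run over a basis of the rational characters of $G$. Put $\lambda_j(g)=\log|\chi_j(\theta(g)^{-1}g)|$ and
$$w(g)=\tfrac12\log\big\|\mathrm{Ad}(\theta(g)^{-1}g)\big\|+\sum_j|\lambda_j(g)|,$$
where the operator norm is taken on the whole exterior algebra of $\mathfrak g$. This is a function on $X$, and $|w(xg)-w(x)|$ is bounded uniformly in $x$ when $g$ stays in a compact set.

For $a\in A_i$, the quantity $1+w(a)$ is comparable to $1$ plus the norm of $a$ in the quotient of $A_i$ by its maximal compact subgroup. By (4.1), it follows that:

- $w$ is proper on $X$;
- the number of $J$-orbits meeting $\{w\le R\}$ grows polynomially in $R$;
- $\operatorname{vol}(xJ)$ grows at most exponentially in $w(x)$.

Whenever $J$ is given, we modify $w$ by a bounded function to make it $J$-invariant.

**4.2.** The next two lemmas are standard in substance (compare [AAG] and [SV]).

**Lemma 4.1.** *Let $J$ be a compact open subgroup.*

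1. *There is a compact open subgroup $J_0$ such that $f(jg)=f(g)$ for all $j\in J_0$, all $g\in\bigcup A_i^-\Omega$, and all right $J$-invariant $f$ transforming by $\mu^{\pm1}$.*
2. *The space $\mathcal S(X)^J$ is finitely generated over the Bernstein centre.*
3. *Let $f$ be $J$-invariant, transform by $\mu^{-1}$, and be finite under the Bernstein centre. Then $f$ grows at most exponentially in $w$.*

*Proof.* The product map $H\times\bar P_i\to G$ is submersive. So every $j$ near $1$ can be written $h\bar p$, with $h\in\ker\mu$ and $\bar p\in\bar P_i$ near $1$. The elements $g^{-1}\bar pg$, for $g\in A_i^-\Omega$, are uniformly near $1$. This gives (1).

Shrink $J_0$ so that $\mu$ is trivial on $H\cap J_0$, and let $f_0\in\mathcal S(X)^{J_0}$ have support $HJ_0$. By (1), every $J$-invariant $f\in\mathcal S(X)^\vee$ agrees on $\bigcup A_i^-\Omega$ with the coefficient $g\mapsto\langle gf,f_0\rangle$, up to a constant.

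In particular, $f=0$ if $f$ is orthogonal to the representation generated by $f_0$. That representation therefore contains $\mathcal S(X)^J$, which gives (2). In (3), $f$ generates a representation of finite length, and the coefficients of such a representation have moderate growth. ∎

**Lemma 4.2.** *Let $P=MU$ be a $\theta$-split parabolic subgroup containing $P_i$. Let $(a_l)$ be a sequence in $A_i$, central in $M$, such that $\mathrm{Ad}(a_l)\to0$ on $\operatorname{Lie}U$.*

1. *Let $J$ have an Iwahori factorization $J_{\bar U}J_MJ_U$. There is $c>0$ such that, for each $m\in M$ and all $l$ large enough in terms of $m$,*
$$\operatorname{vol}_X(a_lmJ)=c\,\delta_P(a_lm)^{-1}\operatorname{vol}_{X_M}(mJ_M).$$
2. *Suppose that $\epsilon_j\lambda_j(a_l)\ge0$ for fixed signs $\epsilon_j$. There is $C$ such that, for all $m\in M$ and all $l$,*
$$w(a_lm)-w(a_l)\ \ge\ -\log\delta_P(m)+\sum_j\epsilon_j\lambda_j(m)-C .$$

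*Proof.* (1) Put $g=a_lm$. One has $\operatorname{vol}_X(gJ)=\operatorname{vol}(J)/\operatorname{vol}_H(H\cap gJg^{-1})$, and likewise on $X_M$.

Since $H\cap\bar P=H\cap M$, the space $(H\cap M)\backslash H$ is open in $\bar P\backslash G$. Near the origin it is identified with a neighbourhood of $1$ in $U$, and its invariant measure is there a Haar measure of $U$. Choose a continuous local section $u\mapsto s(u)\in H\cap\bar Pu$ with $s(1)=1$.

As $l$ grows, $gJ_Ug^{-1}$ shrinks to $1$, while $gJ_{\bar U}J_Mg^{-1}$ contains a fixed neighbourhood of $1$ in $\bar P$. For large $l$, the group $H\cap gJg^{-1}$ therefore consists of the elements $hs(u)$ with $h\in H\cap mJ_Mm^{-1}$ and $u\in gJ_Ug^{-1}$. Its volume is a constant times $\delta_P(g)\operatorname{vol}(H\cap mJ_Mm^{-1})$.

(2) For $g\in M$, the element $\theta(g)^{-1}g$ acts on the top exterior power of $\operatorname{Lie}\bar U$ by a scalar of absolute value $\delta_P(g)^{-2}$. So the first term of $w(g)$ is at least $-\log\delta_P(g)$. For $g=a_l$, equality holds up to a bounded error. Finally, $|\lambda_j(a_lm)|-|\lambda_j(a_l)|\ge\epsilon_j\lambda_j(m)$. ∎

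**4.3.** From now on we assume the analogue of the inequality of Benoist and Kobayashi [BK]. For every $a$ in a split torus of $H$, we require
$$\sum_{\lambda\text{ on }\mathfrak h}\big|\log|\lambda|\big|\ \le\sum_{\lambda\text{ on }\mathfrak g/\mathfrak h}\big|\log|\lambda|\big|,\tag{4.2}$$
where $\lambda$ runs over the eigenvalues of $\mathrm{Ad}(a)$, counted with multiplicity.

The pairs $(M,M\cap H)$ inherit (4.2). Indeed $\theta$ exchanges $\mathfrak u$ and $\bar{\mathfrak u}$, so its two eigenspaces in $\mathfrak u\oplus\bar{\mathfrak u}$ are isomorphic $(M\cap H)$-modules.

**Lemma 4.3.** *The representation $L^2(X,\mu)$ is tempered.*

*Proof.* Let $\Xi$ be Harish-Chandra's function for a special maximal compact subgroup $G_0$. We use its usual estimates [Wa, II.1]. By the Cartan decomposition of $H$ and (4.2), the integral of $\Xi$ over $\{h\in H:\log\|h\|\le R\}$ grows polynomially in $R$.

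The diagonal coefficient of $1_{HG_0}$ at $g$ is a constant times
$$\operatorname{vol}_H(H\cap G_0gG_0)\,/\operatorname{vol}(G_0gG_0).$$
Since $\operatorname{vol}(G_0gG_0)^{-1}\ll\Xi(g)^2$, it is bounded by $\Xi(g)$ times a polynomial in $\log\|g\|$. Every $f\in\mathcal S(X)$ is dominated by a finite combination of translates of $1_{HG_0}$, so its diagonal coefficient obeys a bound of the same kind.

The square of such a coefficient has polynomially growing integral over the powers of a compact set. The spectral radius argument of [CHH, Theorem 1] then gives temperedness. ∎

The next lemma uses Shnol's truncation argument.

**Lemma 4.4.** *Every non-zero finitely generated subrepresentation $Y$ of $\mathcal B(X)$ has an irreducible tempered quotient.*

*Proof.* Let $f_1,\dots,f_m$ generate $Y$, and put $v(R)=\sum_i\int_{w\le R}|f_i|^2$. This function is non-decreasing, eventually positive, and of polynomial growth. So there is a sequence $(R_l)$ with $v(R_l+l)/v(R_l-l)\to1$. Put
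$$\tau_lf=v(R_l)^{-1/2}\,1_{\{w\le R_l\}}f.$$

For $f\in Y$, the sequence $\tau_lf$ is bounded in $L^2$. Moreover $\|\tau_l(gf)-g\tau_lf\|\to0$, uniformly for $g$ in compact sets. After passing to a subsequence, $\lim\langle\tau_lf,\tau_lf'\rangle$ is an invariant semi-definite form on $Y$. It is non-zero because $\sum_i\|\tau_lf_i\|^2=1$.

The diagonal coefficients of this form are limits, uniformly on compact sets, of diagonal coefficients of $L^2(X,\mu)$. Now apply Lemma 4.3 and 2.3. ∎

**4.4.** We come to the main result of this section.

**Theorem 4.5.** *Let $Q$ be a non-zero subrepresentation of $\mathcal B(X)/\mathcal S(X)$ generated by one vector. There is a non-zero morphism*
$$Q\to i_P^G(\sigma\delta_P^{\,t})\otimes\chi,$$
*where $P$ is $\theta$-split (possibly $P=G$), $\sigma$ is irreducible and tempered, $t\ge0$, and $\chi$ is a positive character of $G$.*

*Proof.* Let $f\in\mathcal B(X)^J$ represent a generator of $Q$, with $J$ good. Put
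$$u(x)=-\log\big(|f(x)|\operatorname{vol}(xJ)^{1/2}\big),\qquad t=\liminf_{x\to\infty}\frac{u(x)}{w(x)} .$$
Since $u$ is bounded below, $0\le t\le\infty$.

*First case: $t=\infty$.* The elements $h\in\mathcal H(G,J)$ with $hf\in\mathcal S(X)$ form a left ideal. Let $h_1,\dots,h_m$ generate it. We claim that $(h_if)_i$ lies in the image of
$$\eta:\mathcal S(X)^J\to(\mathcal S(X)^J)^m,\qquad f'\mapsto(h_if')_i .$$

Suppose not. By Lemma 4.1(2) and Krull's intersection theorem, some linear form on $\operatorname{coker}\eta$ is finite under the centre and does not vanish on $(h_if)_i$. It is given by functions $\Psi_1,\dots,\Psi_m$ as in Lemma 4.1(3), with $\sum h_i^\vee\Psi_i=0$.

Since $t=\infty$, the function $f$ can be integrated against any function of exponential growth. Hence
$$\sum_i\langle h_if,\Psi_i\rangle=\Big\langle f,\sum_ih_i^\vee\Psi_i\Big\rangle=0,$$
a contradiction.

Choose then $f'\in\mathcal S(X)^J$ with $h_i(f-f')=0$ for all $i$. The subrepresentation of $\mathcal B(X)$ generated by $f-f'$ maps onto $Q$, bijectively on $J$-fixed vectors. As $J$ is good, it is isomorphic to $Q$. Lemma 4.4 gives a tempered quotient of $Q$, which proves the theorem with $P=G$.

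*Second case: $t<\infty$.* Put $v=u-tw$, so that $\liminf v/w=0$. We choose points of slowest decay by the device of Ekeland's variational principle.

Given $l\ge1$, take $y\in X$ with $v(y)\le w(y)/2l$ and $w(y)$ very large. The function
$$x\mapsto v(x)+|w(x)-w(y)|/l$$
tends to infinity with $x$. It therefore attains its minimum, which is at most $w(y)/2l$, at some point $x_l$. On the compact set $\{w\le l\}$, the function exceeds $w(y)/2l$ if $w(y)$ is large enough. Thus $w(x_l)>l$ and $f(x_l)\ne0$.

Minimality and the triangle inequality give, for every $x\in X$,
$$\frac{|f(x)|\operatorname{vol}(xJ)^{1/2}}{|f(x_l)|\operatorname{vol}(x_lJ)^{1/2}}\le\exp\Big(-t\big(w(x)-w(x_l)\big)+\frac{|w(x)-w(x_l)|}{l}\Big).\tag{4.3}$$

Apply (4.1) to $x_l$ and pass to a subsequence. We may assume that $i$ is fixed, and that on the $A_i^-$-components the absolute value of each simple root is constant or tends to $0$. The constant ones are the simple roots of the Levi factor of a $\theta$-split parabolic subgroup $P=MU\supset P_i$.

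After a further extraction, $x_l\in Ha_lg_0J$, with $g_0$ fixed and $(a_l)$ satisfying all the hypotheses of Lemma 4.2.

Let $E$ be the inverse image of $Q$ in $\mathcal B(X)$. For $f'\in E$, the sequence $f'(a_l)/f(a_lg_0)$ is bounded by (4.3). It is eventually zero if $f'\in\mathcal S(X)$. Since $E$ has countable dimension, we may assume that
$$\ell(f')=\lim_l f'(a_l)/f(a_lg_0)$$
exists for every $f'$. This defines a linear form on $Q$, with $\ell(g_0f)=1$.

The form $\ell$ transforms by $\mu$ under $M\cap H$, because $a_l$ is central in $M$. It is $U$-invariant by Lemma 4.1(1), because conjugation by $a_l$ contracts $U$.

Put $\chi=\exp(-t\sum_j\epsilon_j\lambda_j)$. Fix a compact open subgroup $J'$ with an Iwahori factorization for $P$. Apply (4.3) to $x=a_lmg$, for fixed $m\in M$ and $g\in G$, and let $l\to\infty$. Lemma 4.2 gives
$$|\ell(mgf)|\le C_g\,\delta_P(m)^{1/2+t}\,\chi(m)\,\operatorname{vol}_{X_M}(mJ'_M)^{-1/2},$$
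with $C_g$ independent of $m$.

Consequently, the assignment
$$f'\mapsto\big(m\mapsto\delta_P(m)^{-1/2-t}\chi(m)^{-1}\ell(mf')\big)$$
induces a non-zero morphism $r_P(Q)\otimes\delta_P^{-t}\chi^{-1}\to\mathcal B(X_M)$. Its image is finitely generated. By Lemma 4.4 for $M$, it has an irreducible tempered quotient $\sigma$. Frobenius reciprocity concludes the proof. ∎

**4.5.** The pairs of 1.1 satisfy (4.2).

If $K$ is a field, the weight spaces in $D^r$ of a split torus of $H$ are modules over the simple algebra $K\otimes D$. Between two of them, the $K\otimes D$-linear maps form a space of half the dimension of the space of $D$-linear maps. So (4.2) is an equality.

In the linear case, (4.2) becomes
$$\sum_{i,j}|y_i-y_j|+\sum_{i,j}|y'_i-y'_j|\le2\sum_{i,j}|y_i-y'_j|\qquad(y,y'\in\mathbb R^k).$$
The right side minus the left side is $2\int_{\mathbb R}(\#\{y_i\le s\}-\#\{y'_i\le s\})^2ds$.

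Theorem 1.5 now follows from Theorem 4.5 and (H2).

## 5. Periods of the standard modules $I_z$

We return to $G=\mathrm{GL}_r(D)$ and fix a block $\mathfrak s$.

**5.1.** Let $\Lambda\subset\operatorname{Spec}Z$ be the set of selfdual $z$ in which every selfdual cuspidal representation of odd multiplicity has a parameter satisfying (a) and (b). In the Shalika case we use $K=F\times F$. If all members of $z$ are unitary, then Theorem 1.1 shows that $\pi_z$ is distinguished if and only if $z\in\Lambda$.

Call a variety *elementary* if it is isomorphic to some $\mathbb A^a\times\mathbb G_m^b$. An elementary variety has trivial Picard group.

**Lemma 5.1.** *The set $\Lambda$ is a finite disjoint union of closed elementary subvarieties. The points whose members are all unitary are Zariski dense in it.*

*Proof.* The variety $\operatorname{Spec}Z$ is a product of symmetric powers of $\mathbb G_m$, one for each inertial class. Two classes exchanged by duality contribute a graph, which is isomorphic to one symmetric power.

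On a selfdual class, choose the coordinate so that duality is $x\mapsto x^{-1}$. A selfdual multiset is then the set of roots of a unique polynomial $(T-1)^a(T+1)^bQ(T)$, with $a,b\in\{0,1\}$ and $Q$ monic and palindromic of even degree. For fixed $(a,b)$ these polynomials form an affine space, and the condition defining $\Lambda$ only restricts $(a,b)$.

Density follows from the density of the unit circle in $\mathbb G_m$. ∎

**5.2.** Let $r=2k$ and $H=\mathrm{GL}_k(D)\times\mathrm{GL}_k(D)$. For a character $\chi$ of $F^\times$, put $\mu_\chi(g^+,g^-)=\chi(\mathrm{Nrd}\,g^+/\mathrm{Nrd}\,g^-)$ and $\mathcal S_\chi=\operatorname{ind}_H^G\mu_\chi$. Thus $\mathcal S_1=\mathcal S_{F\times F}$. Write $\mathrm{Sh}_k$ for the Shalika module of $\mathrm{GL}_{2k}(D)$, and write $\chi$ also for $\chi\circ\mathrm{Nrd}$.

The next lemma is the usual unfolding (see [SV]), with its boundary terms retained.

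**Lemma 5.2.** *The module $\mathcal S_\chi$ contains $\mathrm{Sh}_k$. The quotient has a filtration with graded pieces*
$$\mathcal T_c=\chi\nu^{cd/2}\times\mathrm{Sh}_{k-c}\times\chi^{-1}\nu^{-cd/2},\qquad1\le c\le k,$$
*where the outer factors are characters of $\mathrm{GL}_c(D)$. The restriction map $\operatorname{Hom}_G(\mathcal S_\chi,\pi)\to\operatorname{Hom}_G(\mathrm{Sh}_k,\pi)$ is bijective in each of the following cases:*

1. *$\pi=I_z$, and $z$ does not contain the character $\chi\nu^{d/2}$ of $D^\times$;*
2. *$\pi$ is irreducible and tempered, and $\chi$ is unitary.*

*Proof.* Let $P$ be the standard parabolic subgroup with Levi factor $H$. Then $\operatorname{ind}_H^P\mu_\chi$ is realized on $C_c^\infty(\mathrm M_k(D))$. Apply the Fourier transform and filter by rank.

The matrices of rank $k-c$ form one $H$-orbit. The stabilizer of a point lies in a parabolic subgroup $Q$ of type $(c,2k-2c,c)$. It is the product of the unipotent radical of $Q$, the two outer Levi factors, and the Shalika subgroup of the middle factor.

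On the fibre, the Shalika subgroup acts by a Shalika character and the unipotent radical of $Q$ acts trivially. An element $(g,g')$ of the outer factors acts by $\delta_P\mu_\chi$. Since
$$\delta_P\delta_Q^{-1/2}(g,g')=(\nu(g)/\nu(g'))^{dk-d(2k-c)/2}=(\nu(g)/\nu(g'))^{cd/2},$$
induction to $G$ gives the filtration.

It remains to see that $\operatorname{Ext}^i_G(\mathcal T_c,\pi)=0$ for all $i$ and all $c\ge1$. In case (1), every cuspidal support occurring in $\mathcal T_c$ contains $\chi\nu^{d/2}$. So the Bernstein centre separates $\mathcal T_c$ from $\pi$.

In case (2), use second adjunction. Let $a=\mathrm{diag}(t,1,t^{-1})$, with $t\in F^\times$ and $|t|>1$. It acts on the representation inducing $\mathcal T_c$ by a scalar of absolute value $>1$. By Casselman's criterion, its eigenvalues on $r_{\bar Q}(\pi)$ have absolute value $\le1$. ∎

In particular, the irreducible tempered quotients of $\mathcal S_{\rm Sh}$ are the $\pi_\phi$ with $\phi\in\Phi_{\rm Sh}$.

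**5.3.** We now apply the geometric lemma to (3.1).

**Proposition 5.3.** *Let $\mathcal S$ be $\mathcal S_K$ with $K$ a field, or $\mathcal S_{\rm Sh}$. Then $\operatorname{Hom}_G(\mathcal S,I_z)$ has dimension at most one, and is zero unless $z\in\Lambda$.*

*Proof.* If $K$ is a field, put $\mu=1$. In the Shalika case, Lemma 5.2(1) lets us replace $\mathcal S$ by $\mathcal S_\chi$, with $\chi=|\cdot|^u$ and $u$ real and large; put $\mu=\mu_\chi$. We have to bound $\operatorname{Hom}_H(I_z^\vee,\mu^{-1})$.

Let $j\in K$ be a non-zero element of trace zero. Then $H$ is the fixed group of $\theta=\mathrm{Ad}(j)$.

There are finitely many $H$-orbits of flags in $V=D^r$ of the type given by (3.1). For each flag there is a decomposition $V=\bigoplus_{a,b}V_{ab}$, with $jV_{ab}=V_{ba}$, such that the $a$-th step of the flag is $\bigoplus_{a'\le a,\,b}V_{a'b}$.

Let $P$ be the stabilizer of the flag, and put $L=\prod\mathrm{GL}(V_{ab})$ and $Q=(P\cap\theta P)U_P$. By the geometric lemma in the form of [Of, section 4], the dimension to be bounded is at most the sum, over the orbits, of
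$$\dim\operatorname{Hom}_{L\cap H}\Big(r_L\big(\textstyle\bigotimes_a\sigma_a^\vee\nu^{-s_a}\big),\ \delta\mu^{-1}\Big),\qquad\delta=\delta_{P\cap H}\,\delta_Q^{-1/2}.\tag{5.1}$$

We compute $\delta$. The space $\mathfrak q/(\mathfrak p\cap\theta\mathfrak p)\simeq\mathfrak u\cap\theta\bar{\mathfrak u}$ is carried by $\theta$ to its dual. So $\delta_Q=\delta_{P\cap\theta P}$ on $L\cap H$. Hence $\delta^2$ is the ratio of the absolute values of the determinants on the two eigenspaces of $\theta$ in $\mathfrak p\cap\theta\mathfrak p$.

Only the $\theta$-stable blocks $\operatorname{Hom}(V_{bb},V_{aa})$ can contribute to this ratio. If $K$ is a field, the two eigenspaces in each such block have the same dimension. So $\delta$ is trivial on the split centre of $L\cap H$, and $\delta=1$.

If $K=F\times F$, let $k_a=\dim V_{aa}^+-\dim V_{aa}^-$, where the signs refer to the eigenspaces of $j$. Then
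$$\delta=\prod_a\big(\nu(g_a^+)/\nu(g_a^-)\big)^{c_a},\qquad c_a=\frac d2\Big(\sum_{b>a}k_b-\sum_{b<a}k_b\Big).$$

Suppose that (5.1) is non-zero. On every irreducible subquotient of the Jacquet module, the centre of $\mathrm{GL}(V_{ab})$ acts with absolute value $\nu^{-s_a}$. If $K=F\times F$, the scalars on $V_{aa}$ give
$$-s_a\dim V_{aa}=k_a(c_a-u).$$
For large $u$, this forces $k_a=0$ for all $a$. So $\delta=1$ in this case too.

In both cases, the scalars on $V_{ab}+V_{ba}$ now give $s_a+s_b=0$ whenever $V_{ab}\ne0$. The $s_a$ are strictly decreasing, and for each $a$ some $V_{ab}$ is non-zero. Hence $V_{ab}\neq0$ exactly when $a+b=t+1$.

Such decompositions form at most one $H$-orbit. Indeed, for $a\ne b$ the $K\otimes D$-module $V_{ab}\oplus V_{ba}$ is induced from $V_{ab}$, and the class of the middle summand is then determined. For this orbit, the space in (5.1) is the tensor product of:

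- one factor for each $a<t+1-a$, which is a line if $\sigma_{t+1-a}\simeq\sigma_a^\vee$ and is zero otherwise;
- if $t$ is odd, the space of $\mu^{-1}$-equivariant forms on $\sigma_{(t+1)/2}^\vee$, for the smaller pair of the same kind.

The cuspidal support of $\sigma_{(t+1)/2}$ is unitary. So, by Lemma 5.2(1), the dimension of the last factor does not change if $\chi$ is replaced by $1$. It is at most one, by multiplicity one. If the tensor product is non-zero, Theorem 1.1 applied to the middle factor gives $z\in\Lambda$. ∎

**5.4.** In the linear case, let the matrix exchanging the two factors of $H$ act by left translation. This splits $\mathcal S_1=\mathcal S^+\oplus\mathcal S^-$. By Theorem 1.1, the irreducible tempered quotients of $\mathcal S^\pm$ in $\mathfrak s$ are the $\pi_z$ with $z\in\Sigma^\pm$.

**Proposition 5.4.** *One has $\dim\operatorname{Hom}_G(\mathcal S^\pm,I_z)\le1$ for all $z$. The Zariski closure of $\Sigma^\pm$ is a finite disjoint union of elementary varieties.*

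*Proof.* Let $z_0=\{\nu^{d/2},\nu^{-d/2}\}$, a pair of characters of $D^\times$. Let $\Lambda_1$ be the set of $z\in\Lambda$ containing $z_0$. If it is non-empty, it is the image of the set $\Lambda'$ attached to a block of $\mathrm{GL}_{r-2}(D)$ under the closed embedding $z'\mapsto z'+z_0$.

By (H3), one has $e\mathcal T_c=0$ for $c\geq2$. Also by (H3), $e\mathcal T_1$ is the direct image of $e\,\mathrm{Sh}_{k-1}$ under this embedding. Lemma 3.1, Lemma 5.2 and Proposition 5.3 therefore give
$$\dim\operatorname{Hom}_G(\mathcal S_1,I_z)\le1_\Lambda(z)+1_{\Lambda_1}(z).\tag{5.2}$$
Together with Lemma 5.1, this shows that $\overline{\Sigma^+}\cup\overline{\Sigma^-}=\Lambda$.

Let $z'\in\Lambda'$ have unitary members. The representations
$$\pi_{z'}\times\mathrm{St}_{\mathrm{GL}_2(D)}\qquad\text{and}\qquad\pi_{z'}\times\nu^{iy}\times\nu^{-iy}\quad(y\in\mathbb R)$$
are tempered and distinguished. Their root numbers are opposite, because the Steinberg representation has root number $-1$. The first has cuspidal support $z'+z_0$, and this point lies in the Zariski closure of the supports of the second family. By density, $\Lambda_1\subset\overline{\Sigma^+}\cap\overline{\Sigma^-}$.

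The $Z$-module $e\mathcal S^\pm$ is finitely generated, by Lemma 4.1. Its support is therefore closed, and $\operatorname{Hom}_G(\mathcal S^\pm,I_z)\neq0$ for all $z\in\overline{\Sigma^\pm}$. Comparison with (5.2) gives the first assertion. It also gives $\overline{\Sigma^+}\cap\overline{\Sigma^-}=\Lambda_1$.

Each component $C$ of $\Lambda$ thus lies in one of the two closures, and meets the other in $C\cap\Lambda_1$. This intersection is a union of components of $\Lambda_1\simeq\Lambda'$. ∎

## 6. The period module

**6.1.** We prove Theorem 1.3. Let $N$ be the $\mathfrak s$-component of one of the modules $\mathcal S_K$ (with $K$ a field), $\mathcal S_{\rm Sh}$, $\mathcal S^+$ or $\mathcal S^-$. In the last two cases, write $\Sigma$ for $\Sigma^\pm$. We have to show that $N\simeq\mathcal M(\Sigma)$.

We use only the following four properties.

1. $N$ is an orthogonal direct summand of $\mathcal S(X)$, for a symmetric space $X$ of $G$ satisfying (4.2) and a unitary character $\mu$.
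2. The irreducible tempered quotients of $N$ are the $\pi_z$ with $z\in\Sigma$.
3. $\dim\operatorname{Hom}(N,I_z)\le1$ for every $z$.
4. The reduced ring $R=Z/\mathfrak a$, where $\mathfrak a=\bigcap_{z\in\Sigma}\mathfrak m_z$, has trivial Picard group.

All of them have been established except the first in the Shalika case. There, choose a unitary $\chi$ such that no unramified twist of the character $\chi\circ\mathrm{Nrd}$ of $D^\times$ occurs in $\mathfrak s$. By Lemma 5.2, $\mathcal S_{\rm Sh}$ and $\mathcal S_\chi$ then have the same $\mathfrak s$-component.

By Lemma 4.3 and 2.3, the completion $\widehat N\subset L^2(X,\mu)$ is a direct integral of tempered representations $\pi_y$. The decomposition is given by non-zero morphisms $p_y:N\to\pi_y$. By property 2, $\pi_y\simeq\pi_{z(y)}$ with $z(y)\in\Sigma$. Therefore $\mathfrak a$ kills $N$, and no non-zero submodule of $N$ is killed by $e$.

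**6.2.** We first construct the transform.

**Proposition 6.1.** *There is an embedding $N\subset\mathcal M(\Sigma)$ with $eN=e\mathcal M(\Sigma)$. Every $p_y$ extends to a morphism $\mathcal M(\Sigma)\to\pi_y$.*

*Proof.* The $R$-module $eN$ is finitely generated, by Lemma 4.1. By Lemma 3.1, the dual of its fibre at $z$ is $\operatorname{Hom}(N,I_z)$. So its fibres have dimension at most one, and they are non-zero on the dense set $\Sigma$.

Since $R$ is reduced, $eN$ is invertible. By property 4, it is free of rank one.

By Lemma 3.1, an isomorphism $eN\simeq R$ defines a morphism $\iota:N\to\mathcal A/\mathfrak a\mathcal A$ which is bijective on the images of $e$. Its kernel is killed by $e$, so it is zero.

For $z\in\Sigma$, the reduction of $\iota$ modulo $\mathfrak m_z$ spans the line $\operatorname{Hom}(N,I_z)$. This line contains a surjection onto $\pi_z\subset I_z$. Hence $\iota(N)\subset\mathcal M(\Sigma)$, by (3.2). Likewise $p_y$ is a multiple of the reduction modulo $\mathfrak m_{z(y)}$, which maps all of $\mathcal M(\Sigma)$ to $\pi_{z(y)}$. ∎

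**6.3.** Write $\mathcal M=\mathcal M(\Sigma)$ and $Q=\mathcal M/N$. These are finitely generated representations of $G$, and $eQ=0$.

**Proposition 6.2.** *The inclusion $N\subset\widehat N$ extends to an embedding of $\mathcal M$ into $\widehat N$.*

*Proof.* Choose a good $J$ such that all irreducible representations in $\mathfrak s$ have non-zero $J$-fixed vectors. Let $\mathcal H_J$ be the $\mathfrak s$-component of $\mathcal H(G,J)$, and let $B$ be its closure in the reduced $C^*$-algebra of $G$. The algebra $B$ is unital. Its irreducible representations are the $\pi^J$, for $\pi$ irreducible and tempered in $\mathfrak s$.

Let $\mathfrak b\subset\mathcal H_J$ be the annihilator of $Q^J$. Since $Q^J$ is finitely generated over $Z$, the module $\mathcal H_J/\mathfrak b$ embeds in a finite sum of copies of $Q^J$. So every simple module killed by $\mathfrak b$ comes from a subquotient of $Q$, and is not generic.

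By (H1), it follows that $\mathfrak b$ kills no non-zero vector in an irreducible representation of $B$. Every maximal left ideal of $B$ is the annihilator of such a vector. Hence $B\mathfrak b=B$, and we can write
$$1=\sum_ib_ih_i,\qquad b_i\in B,\quad h_i\in\mathfrak b .$$

For $\xi\in\mathcal M^J$, each $h_i\xi$ lies in $N^J$. Since $\widehat N$ is tempered, $B$ acts on $\widehat N^J$, and we may put
$$\kappa(\xi)=\sum_ib_i(h_i\xi)\in\widehat N^J .$$
For almost every $y$, the component of $\kappa(\xi)$ in $\pi_y$ is $\sum_i\pi_y(b_ih_i)p_y(\xi)=p_y(\xi)$. So $\kappa$ is $\mathcal H_J$-linear and is the identity on $N^J$.

It therefore comes from a $G$-morphism $\mathcal M\to\widehat N$. The kernel meets $N$ trivially, so it embeds in $Q$ and is killed by $e$. By Lemma 3.1(1), it is zero. ∎

**6.4.** We finish the proof of Theorem 1.3. By property 1, $\widehat N\cap\mathcal S(X)=N$. So Proposition 6.2 embeds $Q$ in $\mathcal B(X)/\mathcal S(X)$.

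Suppose that $Q\neq0$. By Theorem 4.5, some subrepresentation of $Q$ has a non-zero morphism to $i_P^G(\sigma\delta_P^t)\otimes\chi$, with $\sigma$ tempered and $t\geq0$. By (H2), the image is not killed by $e$. This contradicts $eQ=0$. Hence $N=\mathcal M(\Sigma)$. ∎

**6.5.** *Proof of Corollary 1.6.* By Lemma 3.1(1), an endomorphism of $\mathcal M(\Sigma)$ is determined by its restriction to $e\mathcal M(\Sigma)\simeq R$. So the endomorphism ring is $R$.

In the linear case, there is no non-zero morphism between $\mathcal S^+$ and $\mathcal S^-$. Indeed, each embeds in a product of its irreducible tempered quotients, and they have no such quotient in common. The endomorphism ring is therefore $R^+\times R^-$. This is the ring of functions on $\Sigma^+\sqcup\Sigma^-$ generated by $Z$ and $\varepsilon$, which proves (1).

If $D=F$, then $\Phi_K\subset\Phi_{\rm Sh}$. In each block, reduction gives a morphism $\mathcal M(\Sigma_{\rm Sh})\to\mathcal M(\Sigma_K)$ which is surjective on the images of $e$. This proves (2). ∎

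## 7. Whittaker functions and the space of parameters

In this section $D=F$. We write $(U_0,\psi)$ for the Whittaker datum and $\mathrm{Wh}$ for the functor of $(U_0,\psi)$-coinvariants.

**7.1.** The following lemma is known (see [CS]). We recall a short proof.

**Lemma 7.1.** *On a block, the functors $V\mapsto eV$ and $\mathrm{Wh}$ are $Z$-linearly isomorphic.*

*Proof.* Both functors are exact and commute with direct sums. Both take finitely generated representations to finitely generated $Z$-modules (for $\mathrm{Wh}$, see [BH]).

Since $e\mathcal He=Ze$, each $\mathcal He/\mathfrak m_z\mathcal He$ has exactly one generic constituent. So $\mathrm{Wh}(\mathcal He)$ is an invertible $Z$-module, and hence is free. A generator defines a natural map
$$eV=\operatorname{Hom}(\mathcal He,V)\to\mathrm{Wh}(V).$$

This map is bijective for irreducible $V$, and so for $V$ of finite length. For $V=\mathcal H$, it is then bijective modulo every power of every $\mathfrak m_z$, and therefore bijective. The general case follows from a free presentation. ∎

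*Proof of Theorem 1.2.* Fix a block, and let $R=Z/\mathfrak a$ be as in 6.1. Consider the smooth $R$-valued Whittaker functions in this block on which the Bernstein centre acts through its action on $R$. By Frobenius reciprocity, they represent the functor $V\mapsto\operatorname{Hom}_Z(\mathrm{Wh}(V),R)$.

By Lemmas 7.1 and 3.1, they form the module $\mathcal A/\mathfrak a\mathcal A$. This identification is compatible with evaluation at each $z\in\Sigma$, and it takes $\pi_z\subset I_z$ to the Whittaker model of $\pi_z$.

By (3.2), $\mathcal M(\Sigma)$ is thus the space of smooth $R$-valued Whittaker functions whose value at each $z\in\Sigma$ lies in the Whittaker model of $\pi_z$. For such functions the condition on the centre is automatic.

Now apply Theorem 1.3 and sum over the blocks. A family fixed by an open subgroup is supported on finitely many blocks. In the linear case, the component of $\mathcal R$ in a block is $R^+\times R^-$. ∎

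**7.2.** Let $\mathcal W=\operatorname{ind}_{U_0}^G\psi^{-1}$. The local Langlands correspondence maps the Bernstein centre to $\mathcal O(\mathcal Z)$. We need only two properties of the Emerton–Helm family ([EH, section 6]; see also [Hel]):

- $\mathcal E$ is a $\mathrm{GL}_{2n}(\mathbb C)$-equivariant quotient of $\mathcal W\otimes_Z\mathcal O(\mathcal Z)$;
- its fibre at a tempered parameter $\phi$, which is a smooth point of $\mathcal Z$, is $\pi_\phi$.

*Proof of Corollary 1.4.* We work in one block and, in the linear case, with one sign.

We first check that $\mathcal O(\mathcal Y)^{\mathrm{Sp}_{2n}}=R$. A parameter in the block is determined by its values on finitely many elements of the Weil group and by its monodromy operator. By [Pr], the invariants of $\mathrm{Sp}_{2n}$ are generated by traces of words in these matrices and their symplectic adjoints.

Words involving the monodromy operator are nilpotent, so they have trace zero. The other traces are regular functions of the cuspidal support, so they come from $Z$. Since the parameters in $\Phi$ are dense in $\mathcal Y$, the kernel of $Z\to\mathcal O(\mathcal Y)$ is $\mathfrak a$. This proves the claim.

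An $\mathrm{Sp}_{2n}$-equivariant $\mathcal O(\mathcal Z)$-linear map $\mathcal W\otimes_Z\mathcal O(\mathcal Z)\to\mathcal O(\mathcal Y)$ is therefore the same as a $Z$-linear map $\lambda:\mathcal W\to R$. If it factors through $\mathcal E$, its value $\lambda_\phi$ at each $\phi\in\Phi$ factors through $\pi_\phi$. The converse holds because these points are dense in the reduced scheme $\mathcal Y$.

Finally, a smooth linear map $\mathcal W\to R$ is a smooth $R$-valued $\psi$-Whittaker function. The form $\lambda_\phi$ factors through $\pi_\phi$ exactly when the corresponding function lies in the Whittaker model of $\pi_\phi^\vee\simeq\pi_\phi$. We obtain the space of Theorem 1.2. ∎

## 8. Galois involutions

**8.1.** Let $F/F_0$ be a quadratic extension, and let $A_0$ be a central simple $F_0$-algebra of any degree. Write $A_0\otimes_{F_0}F=\mathrm M_r(D)$, and put $G=\mathrm{GL}_r(D)$ and $H=A_0^\times$. Let $\theta$ be the Galois involution, and put $\pi^*=\pi^{\vee\theta}$.

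We use two known results, for which see [Ma1].

- Irreducible representations have multiplicity at most one. This is due to Flicker and to Coniglio-Guilloton.
- A product of discrete series is distinguished if and only if its factors can be grouped into pairs $\delta,\delta^*$ and single distinguished factors.

By [BP1] and the split case, a discrete series of $G$ is distinguished exactly when its parameter is conjugate-orthogonal. So the distinguished tempered parameters of $G$ form the following set $\Phi$: the parameter $\phi$ is conjugate-orthogonal, and each irreducible conjugate-selfdual summand of odd multiplicity has dimension divisible by the index of $A_0$.

**Theorem 8.1.** *In every block, $C_c^\infty(H\backslash G)$ is the module $\mathcal M(\Sigma)$, where $\Sigma$ is the set of cuspidal supports of the $\pi_\phi$ in the block with $\phi\in\Phi$. If $D=F$, the description of Theorem 1.2 holds, with $\mathcal R$ the image of the Bernstein centre.*

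**8.2.** *Proof.* We check the four properties of 6.1, viewing $G$ as a group over $F_0$.

The $H$-modules $\mathfrak h$ and $\mathfrak g/\mathfrak h$ are isomorphic, so (4.2) is an equality. This gives property 1. Property 2 holds because a unitary representation is distinguished if and only if its contragredient is.

Define $\Lambda$ as the set of $z=z^*$ in which every cuspidal $\rho=\rho^*$ of odd multiplicity is distinguished. Lemma 5.1 holds with $*$ in place of duality.

The automorphism $\theta$ of $\operatorname{End}_D(V)$ is induced by a semilinear bijection $j$ of $V=D^r$, whose square preserves every $D$-subspace. The ring generated by $D$ and $j$ is the commutant of $A_0$, which is simple. With this ring in place of $K\otimes D$, the flags have the decompositions used in the proof of Proposition 5.3. Those with $a+b=t+1$ again form at most one orbit.

In a $\theta$-stable block $\operatorname{Hom}(V_{bb},V_{aa})$, multiplication by a non-zero element of $F$ of trace zero over $F_0$ exchanges the two eigenspaces of $\theta$. So $\delta=1$ in (5.1). Scalars in $F_0^\times$ give $s_a+s_b=0$ whenever $V_{ab}\ne0$.

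Only one orbit therefore contributes. Its contribution has dimension at most one, and is zero unless $z\in\Lambda$. This gives property 3. It also gives $\overline\Sigma=\Lambda$, and hence property 4. Section 6 and paragraph 7.1 now apply. ∎

## References

[AAG] A. Aizenbud, N. Avni, D. Gourevitch, *Spherical pairs over close local fields*, Comment. Math. Helv. 87 (2012).

[ALMSY] U. K. Anandavardhanan, H. Lu, N. Matringe, V. Sécherre, C. Yang, *The sign of linear periods*, arXiv:2402.12106.

[BaM] D. Barbasch, A. Moy, *Whittaker models with an Iwahori fixed vector*, Contemp. Math. 177 (1994).

[BCHN] D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, *Coherent Springer theory and the categorical Deligne–Langlands correspondence*, arXiv:2010.02321.

[BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.

[BK] Y. Benoist, T. Kobayashi, *Tempered reductive homogeneous spaces*, J. Eur. Math. Soc. 17 (2015).

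[BO] Y. Benoist, H. Oh, *Polar decomposition for $p$-adic symmetric spaces*, IMRN (2007).

[Be1] J. Bernstein, *Le « centre » de Bernstein*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[Be2] J. Bernstein, *On the support of Plancherel measure*, J. Geom. Phys. 5 (1988).

[BP1] R. Beuzart-Plessis, *On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad*, Invent. Math. 214 (2018).

[BP2] R. Beuzart-Plessis, *Multiplicities and Plancherel formula for the space of nondegenerate Hermitian matrices*, arXiv:2008.05036.

[BM] P. Broussous, N. Matringe, *Multiplicity one for pairs of Prasad–Takloo-Bighash type*, arXiv:1903.11051.

[BH] C. Bushnell, G. Henniart, *Generalized Whittaker models and the Bernstein center*, Amer. J. Math. 125 (2003).

[BuK] C. Bushnell, P. Kutzko, *Semisimple types in $\mathrm{GL}_n$*, Compositio Math. 119 (1999).

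[CS] K. Y. Chan, G. Savin, *Bernstein–Zelevinsky derivatives: a Hecke algebra approach*, IMRN (2019).

[Co] J. Coutens, *A trace Paley–Wiener theorem for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$*, arXiv:2610.15432.

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. reine angew. Math. 387 (1988).

[DHS] P. Delorme, P. Harinck, Y. Sakellaridis, *Paley–Wiener theorems for a $p$-adic spherical variety*, arXiv:1410.2279.

[DS] P. Delorme, V. Sécherre, *An analogue of the Cartan decomposition for $p$-adic symmetric spaces of split $p$-adic reductive groups*, Pacific J. Math. 251 (2011).

[EH] M. Emerton, D. Helm, *The local Langlands correspondence for $\mathrm{GL}_n$ in families*, arXiv:1104.0321.

[Guo] J. Guo, *Uniqueness of generalized Waldspurger model for $\mathrm{GL}(2n)$*, Pacific J. Math. 180 (1997).

[Hel] E. Hellmann, *On the derived category of the Iwahori–Hecke algebra*, Compositio Math. 159 (2023).

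[JR] H. Jacquet, S. Rallis, *Uniqueness of linear periods*, Compositio Math. 102 (1996).

[JS] H. Jacquet, J. Shalika, *The Whittaker models of induced representations*, Pacific J. Math. 109 (1983).

[Mac] I. G. Macdonald, *Affine Hecke algebras and orthogonal polynomials*, Cambridge University Press, 2003.

[Ma1] N. Matringe, *Gamma factors of intertwining periods and distinction for inner forms of $\mathrm{GL}(n)$*, arXiv:1709.00987.

[Ma2] N. Matringe, *Cuspidal distinction via intertwining periods*, arXiv:2512.19831.

[MS] A. Mínguez, V. Sécherre, *Types modulo $\ell$ pour les formes intérieures de $\mathrm{GL}_n$ sur un corps local non archimédien*, Proc. London Math. Soc. 109 (2014).

[Of] O. Offen, *On parabolic induction associated with a $p$-adic symmetric space*, J. Number Theory 170 (2017).

[PTB] D. Prasad, R. Takloo-Bighash, *Bessel models for $\mathrm{GSp}(4)$*, J. reine angew. Math. 655 (2011).

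[Pr] C. Procesi, *The invariant theory of $n\times n$ matrices*, Adv. Math. 19 (1976).

[Sa] Y. Sakellaridis, *Spherical functions on spherical varieties*, Amer. J. Math. 135 (2013).

[SV] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).

[Sé] V. Sécherre, *Représentations cuspidales de $\mathrm{GL}_r(D)$ distinguées par une involution intérieure*, Ann. Sci. Éc. Norm. Supér. 57 (2024).

[SS] V. Sécherre, S. Stevens, *Smooth representations of $\mathrm{GL}_m(D)$, VI: semisimple types*, IMRN (2012).

[Su] M. Suzuki, *Classification of standard modules with linear periods*, arXiv:2006.15835.

[SX] M. Suzuki, H. Xue, *Linear intertwining periods and epsilon dichotomy for linear models*, Math. Ann. 388 (2024).

[TL] Y. Takaya, M. Lin, *Categorification of local relative Langlands duality*, arXiv:2601.02258.

[Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes $p$-adiques*, J. Inst. Math. Jussieu 2 (2003).

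[Xue] H. Xue, *Epsilon dichotomy for linear models*, Algebra Number Theory 15 (2021).

[YD] A. Yom Din, *A Paley–Wiener theorem for spherical $p$-adic spaces and Bernstein morphisms*, arXiv:2002.10063.

[Zhu] X. Zhu, *Coherent sheaves on the stack of Langlands parameters*, arXiv:2008.02998.
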